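\documentclass[11pt]{article}
\usepackage{amsmath, amsfonts, amssymb, amsthm, a4wide}
\numberwithin{equation}{section}
\newcommand{\pa}[1]{\overline{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\gr}{gr}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{defn}{Definition}[section]
\newtheorem{theorem}{Theorem}
\title{The Coproduct and Gauss Decomposition\\ for Yangians of Arbitrary Type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We study the Yangian defined by Drinfeld currents for an arbitrary symmetric Cartan matrix with parities, and more generally for a matrix of rational structure functions. We prove that it deforms $U(\g[t])$ for a Lie superalgebra $\g$ with a non-degenerate invariant form, that it has a coproduct, and that it has an $R$-matrix whose Gauss decomposition returns the currents. The algebra $\g$ can be larger than the Kac-Moody algebra. As a result, the coproduct formula of Guay, Nakajima and Wendlandt can fail in indefinite type. It becomes correct when the Casimir tensor of $\g$ is used.

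\section{Introduction}
Let $I$ be a finite set of nodes $i$ with parities $\pa{i}$, and let $g_{ij}(u)$, for $i,j\in I$, be rational functions over $\C$ such that
\begin{equation}\label{datum}
g_{ij}(u)=1+a_{ij}u^{-1}+\ldots,\qquad g_{ij}(u)\,g_{ji}(-u)=1 .
\end{equation}
The main example comes from a symmetric matrix $A=(a_{ij})$:
\begin{equation}\label{cartan}
g_{ij}(u)=\frac{u+a_{ij}/2}{u-a_{ij}/2}.
\end{equation}
Let $\widetilde Y$ be the superalgebra generated by elements $x_i^\pm[p]$ of parity $\pa i$ and even elements $N_i[p]$, all linear in $p\in\C[z]$, and by the even coefficients of series $h_i(u)=1+\sum_{r\ge0}h_{i,r}u^{-r-1}$. We require that the $N_i[p]$ and $h_{i,r}$ all commute, and that
\begin{align}
[N_i[p],x_j^\pm[q]]&=\pm\delta_{ij}\,x_j^\pm[pq],\label{r1}\\
h_i(u)\,x_j^\pm[q]\,h_i(u)^{-1}&=x_j^\pm[g_{ij}(u-z)^{\pm1}q],\label{r2}\\
[x_i^+[p],x_j^-[q]]&=\delta_{ij}\Res\, p(u)q(u)h_i(u).\label{r3}
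\end{align}
Here functions of $u$ are expanded at infinity, $\Res$ is the coefficient of $u^{-1}$, and all commutators are supercommutators. As usual, $\widetilde Y=\widetilde Y^-\otimes Y^0\otimes\widetilde Y^+$, where $Y^0$ is a polynomial algebra and $\widetilde Y^\pm$ are free. The algebra is graded by $\mathbb Z^I$, with $x_i^\pm[p]$ of weight $\pm\alpha_i$. We write $\hgt\beta$ for the sum of the coordinates of $\beta$, and $\beta>0$ if they are non-negative and not all zero. Let $\theta$ be the anti-automorphism of the underlying associative algebra that fixes $Y^0$ and exchanges $x_i^+[p]$ with $x_i^-[p]$.

It remains to impose the Serre relations. For a monomial $y=x^+_{i_1}[p_1]\cdots x^+_{i_n}[p_n]$ and a word $\bj=j_1\cdots j_n$ in $I$, set
\begin{equation}\label{symbol}
y_{\bj}(z_1,\ldots,z_n)=\sum_\sigma\;\prod_k p_k(z_{\sigma(k)})
\prod_{k<l,\ \sigma(k)>\sigma(l)}(-1)^{\pa{i}_k\pa{i}_l}\,g_{i_ki_l}(z_{\sigma(k)}-z_{\sigma(l)}),
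\end{equation}
where the sum is over the $\sigma\in S_n$ with $j_{\sigma(k)}=i_k$ for all $k$. We extend this linearly and call the family $(y_\bj)$ the \emph{symbol} of $y$. The following facts are read off from \eqref{symbol}.
\begin{itemize}
\item[(S1)] The symbols of a given weight have a common denominator, which is a product of factors $z_a-z_b-\text{const}$.
\item[(S2)] Exchanging two adjacent letters of $\bj$, together with their variables, multiplies $y_\bj$ by the sign rule and a factor $g_{ij}(z_a-z_b)$.
\item[(S3)] The operator $\ad N_i[p]$ multiplies $y_\bj$ by $\sum_{j_a=i}p(z_a)$.
\end{itemize}
The symbol of a product is a shuffle product of the symbols, so the elements with zero symbol form an ideal $J\subset\widetilde Y^+$. It is stable under \eqref{r1} and \eqref{r2}. Moving $h_j(u)$ to the right gives
\begin{equation}\label{derivative}
[y,x_j^-[q]]=\Res\, q(u)\,(\partial_jy)(u)\,h_j(u),
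\end{equation}
where $(\partial_jy)(u)\in\widetilde Y^+((u^{-1}))$ has symbol $y_{\bj j}(z_1,\ldots,z_{n-1},u)$. The $h_{j,r}$ are algebraically independent, so an element $y\in\widetilde Y^+$ of positive weight lies in $J$ exactly when all the commutators \eqref{derivative} lie in $JY^0$. Thus $J$ consists of all possible Serre relations, as in the definition of a contragredient Lie superalgebra.

The \emph{Yangian} $Y$ is the quotient of $\widetilde Y$ by the ideal generated by $J$ and $\theta J$. By \eqref{derivative} it has a triangular decomposition $Y^-\otimes Y^0\otimes Y^+$ with $Y^+=\widetilde Y^+/J$. We write $Y'$ for the subalgebra generated by the $x_i^\pm[p]$ and $h_{i,r}$. Let $\ft$ be the span of the $N_i[1]$, so that weights are linear functions on $\ft$, and put
\[
\rho=\sum_iN_i[1],\qquad T(\xi)=\sum_i\alpha_i(\xi)N_i[z]\quad(\xi\in\ft),\qquad \Box y=y\otimes1+1\otimes y .
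\]

Our main results hold for all data \eqref{datum}. We construct a Lie superalgebra $\g\subset Y$ with finite-dimensional root spaces such that $\gr Y\cong U(\g[t])$ (Theorem \ref{PBW}), and show that it has a non-degenerate invariant form (Theorem \ref{form}). Let $\Omega_\beta\in\g_{-\beta}\otimes\g_\beta$ be the components of its Casimir tensor. Then $Y$ has a coproduct, with values in a completed tensor square, such that
\begin{equation}\label{coproduct}
\Delta(y)=\Box y\quad(y\in\g),\qquad \Delta(T(\xi))=\Box T(\xi)-\sum_{\beta>0}\beta(\xi)\,\Omega_\beta
\end{equation}
(Theorem \ref{Hopf}). It also has an $R$-matrix, which we give in Gauss decomposed form (Theorem \ref{Rmatrix}).

For simple Lie algebras these structures are due to Drinfeld \cite{D1,D2}. For $\mathfrak{sl}_{m|n}$, Gow \cite{Gow} used the Gauss decomposition to identify Stukopin's presentation \cite{St}, with one Serre relation corrected, inside the Hopf algebra $Y(\mathfrak{gl}_{m|n})$. That method starts from a known $R$-matrix, which is not available for a general Cartan matrix.

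Guay, Nakajima and Wendlandt \cite{GNW} wrote down \eqref{coproduct} for every symmetrizable Kac-Moody algebra, using its own Casimir tensor. They proved that it defines a coproduct in affine types other than $A_1^{(1)}$ and $A_2^{(2)}$, and left the indefinite types open. Theorem \ref{failure} shows that their formula already fails for a hyperbolic algebra of rank four. In affine type there are also Poincar\'e-Birkhoff-Witt theorems \cite{GRW,YZ} and $R$-matrices \cite{AGW}. For affine $\mathfrak{sl}_{m|n}$ see \cite{Ueda,VS}.

The shape of our results is modelled on the work of Maulik and Okounkov \cite{MO}. They construct Yangians from geometric $R$-matrices on quiver varieties and also find a Lie algebra larger than the Kac-Moody algebra; see further \cite{BD,SV}, and \cite{COZZ} for quivers with potential. Here we start from the currents, use no geometry, and make no genericity assumption on the $g_{ij}$. So the results cover all symmetrizable Kac-Moody superalgebras and, up to signs, the structure functions of the non-chiral quiver Yangians of \cite{LY}. We identify $\g$ in finite type (Proposition \ref{finite}), but we do not compute its root multiplicities in general.

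Several of our tools come from earlier work. Defining the Serre relations by a shuffle algebra follows Enriquez \cite{En} and Negu\c{t} \cite{N1}. The growth conditions defining $\g$ are a rational analogue of Negu\c{t}'s slope conditions \cite{N2}, and Lemma \ref{span} is a relative of the integrality theorems for cohomological Hall algebras \cite{Ef,DM,DoM}. The maps $D_c$ are the deformed Drinfeld coproducts of Gautam and Toledano Laredo \cite{GTL}. The recursion for the twist $F(s)$ and the method of Section \ref{Gauss} are from Gautam, Toledano Laredo and Wendlandt \cite{GTLW}; see also \cite{Ga}. They obtain the twist from a known coproduct, whereas we obtain the coproduct from the twist.

\section{Maps Between Yangians}
The shift automorphism $\tau_s$ replaces $p(z)$ by $p(z+s)$ and $h_i(u)$ by $h_i(u-s)$. If we enlarge $I$ and extend the matrix $(g_{ij})$, then $Y$ embeds in the new Yangian, and the spaces $Y^\pm_{\pm\beta}$ with $\beta$ supported in $I$ do not change.

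We call distinct nodes $j,j'$ \emph{twins} if $\pa j=\pa{j'}$ and $g_{ij}=g_{ij'}$ for all $i$. Any node can be given a twin by enlarging $I$. Twins will let us handle weights that are multiples of one simple root.

\begin{lemma}\label{twins}
Let $j,j'$ be twins and let $\overline Y$ be the quotient of $Y'$ by $h_j(u)=h_{j'}(u)$. Then $\overline Y$ has a triangular decomposition with the same subalgebras $Y^\pm$. It has a derivation
\[
E_{jj'}:\quad x^+_{j'}[p]\mapsto x_j^+[p],\qquad x_j^-[p]\mapsto-x^-_{j'}[p],
\]
vanishing on the other generators. For $k\ge1$, the map $E_{jj'}$ is injective on $Y^-_{-k\alpha_j}$ and $E_{j'j}$ is injective on $Y^+_{k\alpha_j}$.
\end{lemma}
\begin{proof}
The first claim holds because $h_j(u)h_{j'}(u)^{-1}$ is central. The rule for $E_{jj'}$ respects \eqref{r2} and \eqref{r3}. For $y\in\widetilde Y^+$, the function $(E_{jj'}y)_\bj$ is the sum of the $y_{\bj'}$ in which $\bj'$ arises from $\bj$ by changing one $j$ to $j'$. So $J$ is preserved, and likewise $\theta J$. On each of the two stated spaces, composing with the opposite derivation gives multiplication by $k$.
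\end{proof}

Write $y^{[a]}$ for the element $y$ placed in the $a$th factor of $Y^{\otimes n}$. For distinct complex numbers $c=(c_1,\ldots,c_n)$, put
\begin{gather*}
D_c(N_i[p])=\sum_aN_i[p(z+c_as)]^{[a]},\qquad D_c(h_i(u))=\prod_ah_i(u-c_as)^{[a]},\\
D_c(x_i^+[p])=\sum_a x_i^+\Big[\,p(z+c_as)\prod_{b<a}h_i\big(z+(c_a-c_b)s\big)^{[b]}\Big]^{[a]},
\end{gather*}
and define $D_c(x_i^-[p])$ in the same way with $b>a$. The arguments of $x_i^\pm$ are expanded in $s^{-1}$; their coefficients are polynomials in $z$ with values in the other tensor factors.

\begin{lemma}\label{Drinfeld}
These formulas define a homomorphism $D_c:Y\to Y^{\otimes n}((s^{-1}))$. For $y\in Y^+$, let the $\bj_a$ run over words of weight $\beta_a$, with blocks of variables $z^{(a)}$. Then the expansions in $s^{-1}$ of
\[
y_{\bj_1\cdots\bj_n}(z^{(1)}+c_1s,\ldots,z^{(n)}+c_ns)
\]
form the symbol of a series with coefficients in $Y^+_{\beta_1}\otimes\cdots\otimes Y^+_{\beta_n}$. The corresponding component of $D_c(y)$ is this series multiplied by factors $h_i(\cdot)^{[b]}=1+O(s^{-1})$, one for each variable in a block $a$ and each $b<a$.
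\end{lemma}
\begin{proof}
Relations \eqref{r1} and \eqref{r2} are clear. For \eqref{r3}, consider the $a$th term of $D_c(x_i^+[p])$ and the $b$th term of $D_c(x_j^-[q])$, and call their shifted variables $w$ and $z$. If $a<b$ they lie in different tensor factors. If $a>b$, moving the series $h$ to the right in the two products gives the factors $g_{ij}(w-z)^{-1}$ and $g_{ji}(z-w)$, which are equal. So in both cases the terms supercommute. For $a=b$ the commutator is $\delta_{ij}$ times the residue of $p(u)q(u)D_c(h_i(u))$ at $u=c_as$. These residues add up to the coefficient of $u^{-1}$ at infinity, as required.

Now apply $D_c$ to a monomial of $\widetilde Y^+$ and move the series $h$ to the right. This produces exactly those factors of \eqref{symbol} that join different blocks, which proves the second statement. It also shows that $D_c$ kills $J$. Finally, $\theta$ carries $D_c$ to the same map with the tensor factors in reverse order, so $D_c$ kills $\theta J$.
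\end{proof}
We use this symmetry below to transfer statements from $Y^+$ to $Y^-$.

\section{The Poincar\'e-Birkhoff-Witt Theorem}
\begin{defn}
Let $\g$ be the set of $y\in Y$ such that $D_c(y)=\sum_ay^{[a]}+O(s^{-1})$ for all $n$ and $c$.
\end{defn}
This is a $\theta$-stable Lie superalgebra. It contains the $x_i^\pm[1]$ and the span $\h$ of $\ft$ and the $h_{i,0}$. Put $\g^\pm=\g\cap Y^\pm$.

Let $y\in Y^+_\beta$ be nonzero, with $\beta>0$. Consider the functions
\begin{equation}\label{blocks}
y_{\bj_1\cdots\bj_k}(z^{(1)}+s_1,\ldots,z^{(k)}+s_k),
\end{equation}
with all $\bj_a$ non-empty, as rational functions of $s_1,\ldots,s_k$ over $\C(z)$. The degree of such a function is that of its numerator minus that of its denominator. Let $d_k=d_k(y)$ be the largest degree that occurs, with $d_k=-\infty$ for $k>\hgt\beta$. By Lemma \ref{Drinfeld}, the homogeneous terms of degree $d_k$ define an element
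\[
y^{(k)}\in(Y^+)^{\otimes k}\otimes\C(s_1,\ldots,s_k).
\]
The same lemma shows that $y\in\g^+$ if and only if $y$ is fixed by the shifts $\tau_s$ and $d_k(y)<0$ for all $k\ge2$. Taking $k=\hgt\beta$ and using (S1), we see that $\g^+_\beta$ is finite-dimensional.

For example, let $i\neq j$ and let $B(u)$ be the denominator of $g_{ij}(u)$ in lowest terms. The symbols of weight $\alpha_i+\alpha_j$ are then given by all fractions $P(z,w)/B(z-w)$, so the root space of this weight has dimension $\deg B$.

\begin{lemma}\label{leading}
\begin{itemize}
\item[(a)] The tensor $y^{(k)}$ is supersymmetric under simultaneous permutations of the factors and the $s_a$. It is fixed by shifts in each factor.
\item[(b)] If $y^{(k)}$ is not a polynomial in the $s_a$, then $d_{k-1}>d_k$.
\item[(c)] If $d_l<d_k$ for all $l>k$, then $y^{(k)}\in(\g^+)^{\otimes k}\otimes\C(s_1,\ldots,s_k)$.
\end{itemize}
\end{lemma}
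\begin{proof}
The symmetry follows from (S2) and $g_{ij}(\infty)=1$. Shifting the block $z^{(a)}$ has the same effect as shifting $s_a$, which does not change the leading term. This proves (a).

Write a function \eqref{blocks} of degree $d_k$ as $P/Q$, with $Q$ as in (S1). Let $P_0$ and $Q_0$ be the top homogeneous parts of $P$ and $Q$ in the $s_a$.

For (b), we may assume by (a) that $P_0/Q_0$ has a pole along $s_1=s_2$. If $e$ factors of $Q$ involve $s_1-s_2$, then $(s_1-s_2)^e$ does not divide $P_0$. Substitute $s_1=s_2+t$. In the variables $s_2,\ldots,s_k$, the degree of $P$ drops by at most $e-1$ and the degree of $Q$ drops by $e$. Since $t$ can be absorbed into $z^{(1)}$, we get $d_{k-1}\ge d_k+1$.

For (c), divide one block into $m\ge2$ smaller blocks, shifted by new variables $t_1,\ldots,t_m$. We have $\deg_{s,t}P\ge\deg_sP+\deg_tP_0$, and for $Q$ equality holds, factor by factor. Hence
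\[
\deg_t(P_0/Q_0)\le d_{k+m-1}-d_k<0 .
\]
Together with (a), this places that tensor factor in $\g^+$.
\end{proof}

For $x\in\g^\pm$ of weight $\beta$, put $x_{(r)}=(\hgt\beta)^{-r}(\ad T(\rho))^rx$. On $\h$ define $x_{(r)}$ linearly by $N_i[1]_{(r)}=N_i[z^r]$ and $(h_{i,0})_{(r)}=h_{i,r}$. In all cases
\begin{equation}\label{lift}
D_c(x_{(r)})=s^r\sum_ac_a^r\,x^{[a]}+O(s^{r-1}).
\end{equation}
Let $x$ run over weight bases of $\g^-$, $\h$ and $\g^+$, and order the elements $x_{(r)}$ so that these three groups come in that order. By an \emph{ordered monomial} we mean an ordered product in which no odd factor is repeated. Its \emph{degree} is the sum of the indices $r$.

\begin{lemma}\label{span}
The ordered monomials span $Y$.
\end{lemma}
\begin{proof}
It is enough to treat a nonzero $y\in Y^+_\beta$ with $\beta>0$. Let $d=\max_ld_l(y)$, so that $d\ge d_1\geq 0$, and let $k$ be the largest index with $d_k=d$. By Lemma \ref{leading}, $y^{(k)}$ is a supersymmetric tensor of degree $d$ in $(\g^+[t])^{\otimes k}$, where $s_a$ is the variable $t$ of the $a$th factor.

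Let $M\in Y^+$ be an ordered monomial with $k$ factors and degree $d$. By \eqref{lift} we have $d_l(M)\le d$ for all $l$, with strict inequality for $l>k$, and $M^{(k)}$ is the supersymmetrization of the tensor product of the corresponding elements $xt^r$. So by subtracting a combination of such monomials from $y$ we can lower the pair $(d,k)$ lexicographically. The lemma follows by induction.
\end{proof}

\begin{theorem}\label{PBW}
We have $\g=\g^-\oplus\h\oplus\g^+$, and the ordered monomials form a basis of $Y$. Their degree defines an algebra filtration, whose part of degree zero is $U(\g)$, and $x_{(r)}\mapsto xt^r$ gives an isomorphism $\gr Y\cong U(\g[t])$.
\end{theorem}
\begin{proof}
We use twice the fact that a nonzero bi-ideal in the enveloping algebra of a complex Lie superalgebra meets that Lie superalgebra. Let $\Delta_0$ be the coproduct of $U(\g)$. For $n=2$, the map $D_c$ agrees with $\Delta_0$ modulo $s^{-1}$ on the image of $U(\g)$. So the kernel of $U(\g)\to Y$ is a bi-ideal, and hence zero. Next define
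\[
\mathrm{ev}_c:U(\g[t])\to U(\g)^{\otimes n},\qquad xt^r\mapsto\sum_ac_a^rx^{[a]}.
\]
The common kernel of these maps is a bi-ideal, as one sees by concatenating tuples $c$. So it is zero too.

Let $y$ be a non-trivial combination of ordered monomials, of top degree $d$. Let $\bar y\in U(\g[t])$ be the nonzero element obtained from its part of degree $d$ by replacing each $x_{(r)}$ with $xt^r$. By \eqref{lift},
\[
D_c(y)=s^d\,\mathrm{ev}_c(\bar y)+O(s^{d-1}).
\]
Hence $y\ne0$, and $d$ is the largest degree in $s$ of any $D_c(y)$. Since the $D_c$ are homomorphisms, the filtration is multiplicative and $y\mapsto\bar y$ is an injective homomorphism $\gr Y\to U(\g[t])$.

An element of $\g$ has degree zero, so it is a combination of ordered monomials in $\g^-$, $\h$ and $\g^+$. By the Poincar\'e-Birkhoff-Witt theorem for $U(\g)$, it lies in $\g^-\oplus\h\oplus\g^+$. This also gives surjectivity.
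\end{proof}
In particular $\gr Y'\cong U(\g'[t])$, where $\g'$ is spanned by $\g^\pm$ and the $h_{i,0}$.

\begin{corollary}\label{centre}
The centre of $Y$ is freely generated by the non-constant coefficients of the series
\[
b_i(u)=h_i(u)\exp\Big(-\sum_jN_j[\log g_{ij}(u-z)]\Big).
\]
\end{corollary}
\begin{proof}
These coefficients are central by \eqref{r1} and \eqref{r2}, and their leading terms form a basis of $\mathfrak z[t]$, where $\mathfrak z$ is the centre of $\g$. So it suffices to show that the centre of $U(\g[t])$ is $U(\mathfrak z[t])$. By supersymmetrization we need only consider a $\g[t]$-invariant $f\in\g^{\otimes k}[t_1,\ldots,t_k]$. It satisfies $\sum_at_a^r(\ad x)^{[a]}f=0$ for all $r$. By the Vandermonde determinant, $(\ad x)^{[a]}f=0$ for each $a$.
\end{proof}

\section{The Invariant Form}
From now on $D=D_{(1,0)}$. For $y\in\g$ write $D(y)=\Box y+\delta(y)s^{-1}+O(s^{-2})$. Then $\delta(\h)=0$ and
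\begin{equation}\label{cocycle}
\delta([x,y])=[\Box x,\delta(y)]+[\delta(x),\Box y].
\end{equation}
Suppose that $y\in\g_\beta$, $\xi\in\ft$ and $\beta(\xi)=0$. Then $[T(\xi),y]\in U(\g)$ by Theorem \ref{PBW}. Since $D(T(\xi))=s\,\xi\otimes1+\Box T(\xi)$, comparing constant terms gives
\begin{equation}\label{Ty}
\Delta_0[T(\xi),y]=\Box[T(\xi),y]+[\xi\otimes1,\delta(y)].
\end{equation}
For $\beta=\sum_i\beta_i\alpha_i$ put $h_\beta=\sum_i\beta_ih_{i,0}$.

\begin{lemma}\label{delta}
For $\beta>0$, $x\in\g_\beta$ and $y\in\g_{-\beta}$ we have
\[
\delta(x)=-h_\beta\otimes x+\bar\delta(x),\qquad\delta(y)=y\otimes h_\beta+\bar\delta(y),
\]
where $\bar\delta(x)\in\g^+\otimes\g^+$ and $\bar\delta(y)\in\g^-\otimes\g^-$ are super-antisymmetric.
\end{lemma}
\begin{proof}
The term $-h_\beta\otimes x$ comes from the factors $h_i(z-s)$ in Lemma \ref{Drinfeld}. The remainder $\bar\delta(x)$ is zero unless $d_2(x)=-1$, and in that case $x^{(2)}=\bar\delta(x)/(s_1-s_2)$. A leading term of negative degree is not a polynomial, so $d_l(x)<d_2(x)$ for $l>2$ by Lemma \ref{leading}(b). Now apply parts (a) and (c) of that lemma. The statement for $y$ follows by symmetry.
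\end{proof}

\begin{lemma}\label{invariant}
There is an even, supersymmetric, invariant form on $\g$ such that $(\ft,\ft)=0$, $(h_\beta,\xi)=\beta(\xi)$ for $\xi\in\h$, and $[x,y]=(x,y)h_\beta$ for $x\in\g_\beta$, $y\in\g_{-\beta}$. Moreover, if $x\in\g_\beta$ and $\bar\delta(x)=\sum x'\otimes x''$, then
\begin{equation}\label{dual}
\sum x'\,(x'',y)=-[x,y]\qquad\text{for }y\in\g_{-\gamma},\ 0<\gamma<\beta .
\end{equation}
\end{lemma}
\begin{proof}
Let $\beta>0$, $x\in\g_\beta$ and $y\in\g_{-\beta}$. The component of \eqref{cocycle} in $\h\otimes\h$ reads $[x,y]\otimes h_\beta=h_\beta\otimes[x,y]$. So $[x,y]$ is a multiple of $h_\beta$, and the form is defined. It is clearly supersymmetric, and invariant when one of the three arguments lies in $\h$.

For $y\in\g_{-\gamma}$, the component of \eqref{cocycle} in $\g_{\beta-\gamma}\otimes\h$ is \eqref{dual} tensored with $h_\gamma$. Pair \eqref{dual} with $y'\in\g_{\gamma-\beta}$. Since $\bar\delta(x)$ is super-antisymmetric, we get $([x,y],y')=-(-1)^{\pa y\,\pa{y'}}([x,y'],y)$. The Jacobi identity now gives
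\[
[x,[y,y']]=([x,y],y')\,(h_{\beta-\gamma}+h_\gamma),
\]
that is, $(x,[y,y'])=([x,y],y')$. This is invariance for one positive and two negative weights. The other case follows by applying $\theta$.
\end{proof}

The next lemma is the key step. It depends on our having imposed all the Serre relations, so that an element of $Y^+$ is determined by its symbol.

\begin{lemma}\label{key}
Let $\beta>0$ and suppose that $\g_\gamma$ and $\g_{-\gamma}$ are paired non-degenerately for $0<\gamma<\beta$. Let $\m\subset\g_{-\beta}$ be a subspace containing $[\g_{-\gamma},\g_{\gamma-\beta}]$ for all these $\gamma$, and let $U$ be the associative algebra generated by $\m$ and these $\g_{-\gamma}$. Then the orthogonal space $\m^\perp\subset\g_\beta$ supercommutes with $U$.

Suppose further that $[T(\xi),\m]\subset U$ for some $\xi\in\ft$ with $\beta(\xi)=0$ and $\alpha_i(\xi)\ne0$ for some $i$ in the support of $\beta$. Then $\m^\perp=0$.
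\end{lemma}
\begin{proof}
Let $x\in\m^\perp$, so that $[x,\m]=0$. For $y\in\g_{-\gamma}$ and $y'\in\g_{\gamma-\beta}$ we have $([x,y],y')=(x,[y,y'])=0$, and so $[x,y]=0$. This proves the first claim. By \eqref{dual} it also gives $\bar\delta(x)=0$.

Put $x'=[T(\xi),x]$. By \eqref{Ty} and Lemma \ref{delta}, $x'$ is primitive in $U(\g)$, so $x'\in\g_\beta$. For $y\in\m$ we have
\[
[x',y]=[T(\xi),[x,y]]-[x,[T(\xi),y]]=0 .
\]
Hence the finite-dimensional space $\m^\perp$ is stable under $\ad T(\xi)$. By (S3) this operator multiplies symbols by a nonzero linear form in the $z_a$, so it has no eigenvector. Therefore $\m^\perp=0$.
\end{proof}

When $j,j'$ are twins, the derivation $E=E_{jj'}$ preserves $\g^\pm$, by its action on symbols. It satisfies
\begin{equation}\label{Eform}
(Ex,y)+(x,Ey)=0\qquad(x\in\g^+,\ y\in\g^-).
\end{equation}
Indeed, we may assume that $x\in\g_\beta$ and that $[x,y]$ has weight $\alpha_{j'}-\alpha_j$. Then $[x,y]=0$ by Theorem \ref{PBW}. Applying $E$ in $\overline Y$ shows that the left side of \eqref{Eform} times $h_\beta$ is zero, and $h_\beta\neq0$ in $\overline Y$.

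\begin{theorem}\label{form}
The invariant form on $\g$ is non-degenerate.
\end{theorem}
\begin{proof}
This is clear on $\h$ and for the simple roots. We use induction on $\hgt\beta$, for all data \eqref{datum} at once. Since $\theta\g_\beta=\g_{-\beta}$, it is enough to show that any $x\in\g_\beta$ orthogonal to $\g_{-\beta}$ is zero.

If the support of $\beta$ has at least two nodes, apply Lemma \ref{key} with $\m=\g_{-\beta}$. A suitable $\xi$ exists, and $[T(\xi),\m]$ lies in $U(\g)\cap Y^-_{-\beta}\subset U$.

If $\beta=k\alpha_j$ with $k\ge2$, give $j$ a twin $j'$. By \eqref{Eform}, $E_{j'j}x$ is orthogonal to $\g^-$. Its weight $(k-1)\alpha_j+\alpha_{j'}$ falls under the previous case, so it is zero. Then $x=0$ by Lemma \ref{twins}.
\end{proof}

Let $\Omega=\sum_\beta\Omega_\beta$ be the Casimir tensor, where $\Omega_\beta=\sum_ay_a\otimes x_a\in\g_{-\beta}\otimes\g_\beta$ with $(x_a,y_b)=\delta_{ab}$. Put
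\[
\omega=\sum_{\beta>0}\Omega_\beta,\qquad r(\xi)=[\xi\otimes1,\omega]=-\sum_{\beta>0}\beta(\xi)\Omega_\beta,\qquad \widehat T(\xi)=\Box T(\xi)+r(\xi).
\]

\begin{corollary}\label{coboundary}
For $y\in\g$ we have $\delta(y)=[\omega,\Box y]$. If $y\in\g_\beta$ and $\beta(\xi)=0$, then
\begin{equation}\label{star}
\Delta_0[T(\xi),y]=[\widehat T(\xi),\Box y].
\end{equation}
\end{corollary}
\begin{proof}
Let $y\in\g_\beta$ with $\beta>0$, and consider the component of $[\omega,\Box y]$ in $\g_{\beta-\gamma}\otimes\g_\gamma$. For $0<\gamma\le\beta$ it is $-\sum_a[y,y_a]\otimes x_a$, which agrees with $\delta(y)$ by Lemma \ref{delta} and \eqref{dual}. For $\gamma>\beta$ it is a component of $[\Omega,\Box y]=0$. No other $\gamma$ occurs. The case $\beta<0$ is symmetric and $\beta=0$ is trivial. Now \eqref{star} follows from \eqref{Ty}.
\end{proof}

\section{The Coproduct}
Let $Y\widehat\otimes Y$ be the algebra spanned by the infinite sums $\sum_{\beta\ge0}a_\beta$ with $a_\beta\in Y_{\mu-\beta}\otimes Y_{\nu+\beta}$ for fixed $\mu,\nu$. It acts on tensor products of modules whose weights are bounded above. It contains
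\[
\mathcal N=\prod_{\beta>0}Y^-_{-\beta}\otimes Y^+_\beta .
\]
There is a unique $F=F(s)\in1+\mathcal N((s^{-1}))$ such that
\begin{equation}\label{Feq}
\big(s\,\rho\otimes1+\widehat T(\rho)\big)\,F=F\,\big(s\,\rho\otimes1+\Box T(\rho)\big).
\end{equation}
Indeed, in components this reads
\[
\big(-s\hgt\beta+\ad\Box T(\rho)\big)F_\beta=\sum_{0<\gamma\le\beta}(\hgt\gamma)\,\Omega_\gamma F_{\beta-\gamma},
\]
and the operator on the left is invertible. We find that
\begin{equation}\label{Ffirst}
F=1-\omega s^{-1}+O(s^{-2}),\qquad F_{\alpha_j}=(x_j^-\otimes x_j^+)\Big[\frac1{w-z-s}\Big],
\end{equation}
where $z$ and $w$ are the variables of the two factors. Define a homomorphism
\[
\Delta_s:Y\to(Y\widehat\otimes Y)((s^{-1})),\qquad\Delta_s(y)=F\,D(y)\,F^{-1}.
\]
Our aim is to show that $\Delta_s(y)$ is always a polynomial in $s$. By \eqref{Ffirst} and Corollary \ref{coboundary},
\begin{equation}\label{order2}
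\Delta_s(y)=\Delta_0(y)+O(s^{-2})\qquad\text{for }y\in U(\g).
\end{equation}

\begin{lemma}\label{curvature}
For $\xi,\eta\in\ft$, the components $K_\beta$ of $K=[\widehat T(\xi),\widehat T(\eta)]\in\mathcal N$ lie in $Y^-_{-\beta}\otimes\g_\beta$.
\end{lemma}
\begin{proof}
Put $\zeta_\beta=\beta(\eta)\xi-\beta(\xi)\eta$, so that $\beta(\zeta_\beta)=0$. Then
\[
K=-\sum_{\beta>0}[\Box T(\zeta_\beta),\Omega_\beta]+[r(\xi),r(\eta)],
\]
so $K_\beta\in U(\g)\otimes U(\g)$. By \eqref{star}, the element $(1\otimes\Delta_0)K-K_{12}-K_{13}$ equals
\[
[r_{12}(\xi),r_{13}(\eta)]+[r_{23}(\xi),r_{12}(\eta)+r_{13}(\eta)]-(\xi\leftrightarrow\eta).
\]
We must show that this vanishes. Its component of weight $(\mu_1,\mu_2,\mu_3)$, where $\mu_1+\mu_2+\mu_3=0$, is $\mu_1(\xi)\mu_2(\eta)-\mu_1(\eta)\mu_2(\xi)$ times the same component of
\begin{equation}\label{CYB}
[\omega_{12},\omega_{13}]+[\omega_{12},\omega_{23}]+[\omega_{13},\omega_{23}].
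\end{equation}
The scalar is zero if $\mu_2=0$, and \eqref{CYB} only has components with $\mu_1<0<\mu_3$. If $\mu_2>0$, such a component agrees with that of $[\Omega_{12},\Omega_{13}+\Omega_{23}]=0$. If $\mu_2<0$, it agrees with that of $[\Omega_{12}+\Omega_{13},\Omega_{23}]=0$.
\end{proof}

\begin{lemma}\label{DeltaT}
For all $\xi\in\ft$ we have $\Delta_s(T(\xi))=s\,\xi\otimes1+\widehat T(\xi)$.
\end{lemma}
\begin{proof}
For $\xi=\rho$ this is \eqref{Feq}. In general, by \eqref{Ffirst}, the difference of the two sides is a series $e(\xi)s^{-1}+O(s^{-2})$ with coefficients in $\mathcal N$. The constant term of $[\Delta_sT(\rho),\Delta_sT(\xi)]=0$ gives
\begin{equation}\label{eK}
[\widehat T(\rho),\widehat T(\xi)]+[\rho\otimes1,e(\xi)]=0 .
\end{equation}
So $e_\beta(\xi)\in Y^-_{-\beta}\otimes\g_\beta$ by Lemma \ref{curvature}.

We claim that $e_\beta(\xi)=0$. Since $e$ is linear and $e(\rho)=0$, we may assume that $\beta(\xi)=0$. Let $y\in\g_{-\beta}$. Then $[T(\xi),y]\in U(\g)$, so by \eqref{order2} its image under $\Delta_s$ has no term in $s^{-1}$. This means that
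\[
[e(\xi),\Box y]+[\xi\otimes1,y_2]=0,
\]
where $y_2$ is the coefficient of $s^{-2}$ in $\Delta_s(y)$. In weight $(-\beta,0)$ the second term vanishes, and we get $[e_\beta(\xi),1\otimes y]=0$. The claim now follows from Theorem \ref{form}.

By \eqref{eK}, the difference of the two sides therefore commutes with $\Delta_sT(\rho)$. So its leading coefficient commutes with $\rho\otimes1$. No nonzero element of $\mathcal N$ does this, and the difference is zero.
\end{proof}

\begin{lemma}\label{Deltax}
For all $j$ we have $\Delta_s(x_j^\pm[1])=\Box x_j^\pm[1]$.
\end{lemma}
\begin{proof}
We treat $x=x_j^+[1]$; the other case is symmetric. Put $X=\Delta_s(x)-\Box x$. Its components lie in $Y^-_{-\gamma}H\otimes Y^+_{\gamma+\alpha_j}$ with $\gamma\ge0$, where $H$ is the algebra generated by the $h_{j,r}$. Enlarging $I$ does not change the components already present, so we may assume that $j$ has a twin $j'$.

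By \eqref{r3} and \eqref{Ffirst},
\[
[F_{\alpha_j},x\otimes1]=-x_j^+\big[h_j(z-s)^{[1]}-1\big]^{[2]}=\Box x-D(x).
\]
So the component of $X$ with $\gamma=0$ vanishes.

Suppose that $X\neq0$, and let $X_0$ be its leading coefficient in $s$. If $\alpha_j(\xi)=0$, then $[T(\xi),x]=0$. By \eqref{star} and Lemma \ref{DeltaT}, $X$ then commutes with $\Delta_sT(\xi)$, so $X_0$ commutes with $\xi\otimes1$. Hence $X_0$ only has components with $\gamma=k\alpha_j$, where $k\ge1$.

Now pass to $\overline Y$, in which $Y^-H$ and $Y^+$ embed, and let $E=E_{jj'}$. The derivation $\Box E$ kills $r(\rho)$ by \eqref{Eform}, and so it kills $F$ by the uniqueness in \eqref{Feq}. It also kills $D(x)$ and $\Box x$, and hence $X_0$. But $1\otimes E$ kills $X_0$, whose second factors involve only the node $j$. So $(E\otimes1)X_0=0$, and $X_0=0$ by Lemma \ref{twins}. This is a contradiction.
\end{proof}

\begin{theorem}\label{Hopf}
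For every $y\in Y$ the series $\Delta_s(y)$ is a polynomial in $s$. Its value at $s=0$ defines a coassociative, counital homomorphism $\Delta:Y\to Y\widehat\otimes Y$ satisfying \eqref{coproduct}. We have $\Delta(Y')\subset Y'\widehat\otimes Y'$, and
\[
(\tau_s\otimes1)\Delta(y)=F(s)D(y)F(s)^{-1},\qquad\Delta\tau_s=(\tau_s\otimes\tau_s)\Delta .
\]
\end{theorem}
\begin{proof}
The algebra generated by the $x_j^\pm[1]$ and $T(\xi)$ contains $Y'$. So $\Delta_s$ is polynomial on $Y'$ by the last two lemmas, and then \eqref{order2} gives $\Delta_s(y)=\Box y$ for all $y\in\g$.

Let $N=N_i[p]$, and let $\Theta\in\mathcal N$ be the coefficient of a negative power of $s$ in $\Delta_s(N)$. For $y\in\g^-$ we have $[N,y]\in Y'$, so $[\Theta,\Box y]=0$. If $\Theta_\beta$ is a nonzero component of least height, it follows that $[\Theta_\beta,1\otimes\g^-]=0$. Taking leading terms, we obtain a non-constant $f\in S(\g^+[t])$ that is $\g^-$-invariant in $S(\g[t])$. Let $x_a\in\g_\gamma$ and $y_a\in\g_{-\gamma}$ be dual bases. The terms of $[f,y_a]$ that involve $\h[t]$ are
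\[
\sum_r\pm\frac{\partial f}{\partial(x_at^r)}\,h_\g𝛾t^r .
\]
So all partial derivatives of $f$ vanish, which is impossible. Thus $\Delta_s$ is polynomial on all of $Y$.

The uniqueness in \eqref{Feq} gives $(\tau_t\otimes1)F(s)=F(s+t)$ and $(\tau_t\otimes\tau_t)F=F$. The map $D$ has the same covariance, and the two displayed identities follow. The counit kills the $x_i^\pm[p]$, $N_i[p]$ and $h_{i,r}$. Its axioms, and the statement about $Y'$, hold for $D$ and are preserved by conjugation with $F$.

Coassociativity is understood in the completion of $Y^{\otimes3}$ in which the weight $\mu_1$ of the first factor is bounded above and the weight $\mu_3$ of the last is bounded below. The first weights in $\Delta(Y^-)$ are non-positive and the second weights in $\Delta(Y^+)$ are non-negative. So $\Delta\otimes1$ and $1\otimes\Delta$ map $\mathcal N$ into this completion, and the two iterated coproducts are homomorphisms. By \eqref{coproduct} they agree on $\g$ and the $T(\xi)$, and hence on $Y'$.

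Their difference on $N$ commutes with the image of $T(\rho)$, and only has components with $\mu_1\le0\le\mu_3$ and $\hgt(\mu_3-\mu_1)>0$. A nonzero component for which this height is least commutes with $\sum_aT(\rho)^{[a]}$. After we apply $\tau_s\otimes1\otimes\tau_{-s}$, its leading coefficient commutes with $\rho^{[1]}-\rho^{[3]}$, which is impossible. So the difference is zero.
\end{proof}
When $\g$ is finite-dimensional, \eqref{coproduct} shows that $\Delta(Y')\subset Y'\otimes Y'$. Then $Y'$ is a filtered bialgebra whose part of degree zero is the Hopf algebra $U(\g')$, so it has an antipode.

\section{Gauss Decomposition of the $R$-matrix}\label{Gauss}
Let $\mathcal O$ be the category of $Y$-modules that are direct sums of finite-dimensional $\ft$-weight spaces, with weights bounded above by finitely many elements. It is closed under tensor products by Theorem \ref{Hopf}. On any weight space, \eqref{r1} shows that $p\mapsto x_j^\pm[p]$ vanishes on a nonzero ideal of $\C[z]$. So by \eqref{r3} each $h_j(u)$ acts there rationally.

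Conversely, let $V$ be an irreducible highest weight module whose highest vector $v$ satisfies $h_i(u)v=\lambda_i(u)v$ and $N_i[p]v=\nu_i[p]v$, with the $\lambda_i(u)$ rational. Then $V\in\mathcal O$. Indeed, suppose that the weight spaces of depth at most $k$ are finite-dimensional. The $h_j(u)$ act on them rationally by \eqref{r2}. For $q$ in a suitable nonzero ideal and $v'$ of depth $k$, relation \eqref{r3} then shows that $x_j^-[q]v'$ is singular, and so zero. Hence the weight spaces of depth $k+1$ are finite-dimensional.

With $b_i(u)$ as in Corollary \ref{centre}, define an element of $(Y^0\otimes Y^0)[[s^{-1}]]$ by
\[
\R^0(s)=\exp\sum_i\Big(N_i\big[\log h_i(z+s)^{[2]}\big]^{[1]}-N_i\big[\log b_i(z-s)^{[1]}\big]^{[2]}\Big).
\]

\begin{theorem}\label{Rmatrix}
The product
\[
\R(s)=F_{21}(-s)\,\R^0(s)\,F(s)^{-1}=1+\Omega s^{-1}+O(s^{-2})
\]
acts on each weight space of $V\otimes W$, for all $V,W\in\mathcal O$. On tensor products of modules in $\mathcal O$ we have
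\begin{gather*}
\R(s)\,(\tau_s\otimes1)\Delta(y)=(\tau_s\otimes1)\Delta^{\mathrm{op}}(y)\,\R(s),\qquad\R_{21}(-s)\R(s)=1,\\
(1\otimes\Delta)\R(s)=\R_{13}(s)\R_{12}(s),\qquad(\Delta\otimes1)\R(s)=\R_{13}(s)\R_{23}(s),\\
\R_{12}(s_1-s_2)\R_{13}(s_1-s_3)\R_{23}(s_2-s_3)=\R_{23}(s_2-s_3)\R_{13}(s_1-s_3)\R_{12}(s_1-s_2).
\end{gather*}
If $V$ and $W$ are highest weight modules, then after division by one scalar series $\R(s)$ is rational on every weight space.
\end{theorem}
\begin{proof}
By \eqref{datum}, \eqref{r1} and \eqref{r2}, conjugation by $\R^0(s)$ acts as
\begin{equation}\label{R0}
x_j^\pm[p]^{[1]}\mapsto x_j^\pm\big[p\,(h_j(z+s)^{[2]})^{\pm1}\big]^{[1]},\qquad
x_j^\pm[p]^{[2]}\mapsto x_j^\pm\big[p\,(h_j(z-s)^{[1]})^{\mp1}\big]^{[2]}.
\end{equation}
So it carries $D_{(1,0)}$ to the opposite of $D_{(0,1)}$, and the intertwining property follows from Theorem \ref{Hopf}. Substituting the definition of $b_i(u)$ gives $\R^0_{21}(-s)\R^0(s)=1$ and $\R^0(s)=1+\Omega_0s^{-1}+\ldots$. This proves unitarity and the stated expansion. The recursion \eqref{Feq} shows that $F(s)$ is rational on each weight space. The last assertion then follows from \eqref{R0} by induction on the depth.

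Now take three modules, shifted by $\tau_{s_1},\tau_{s_2},\tau_{s_3}$, and work over $\C((s_3^{-1}))((s_2^{-1}))((s_1^{-1}))$. Let $F_{(12)3}$ be the solution of \eqref{Feq} for the pair formed by the tensor product of the first two modules and the third, and define $F_{1(23)}$ similarly. Both $F_{(12)3}F_{12}$ and $F_{1(23)}F_{23}$ are unipotent triangular operators that conjugate $\sum_aT(\rho)^{[a]}$ to the iterated coproduct of $T(\rho)$. Such an operator is unique, by the recursion used for \eqref{Feq}. Call it $F_{123}$, and define $F_{abc}$ likewise for the other orders of the factors.

By the intertwining property, $\R_{12}$ conjugates $F_{(12)3}$ to $F_{(21)3}$, and $\R_{23}$ conjugates $F_{1(23)}$ to $F_{1(32)}$. Hence
\[
\R_{12}F_{123}=F_{213}\R^0_{12},\qquad\R_{23}F_{123}=F_{132}\R^0_{23},
\]
and the same holds for every order. Since the $\R^0_{ab}$ commute, both sides of the Yang-Baxter equation equal $F_{321}\R^0_{12}\R^0_{13}\R^0_{23}F_{123}^{-1}$. Also $(1\otimes\Delta)\R^0=F_{23}\R^0_{13}\R^0_{12}F_{23}^{-1}$, so
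\[
(1\otimes\Delta)\R=F_{231}\R^0_{13}\R^0_{12}F_{123}^{-1}=\R_{13}\R_{12}.
\]
The two ends are series in $s_1^{-1}$ with coefficients polynomial in $s_2$ and $s_3$, so we may put $s_2=s_3=0$. The remaining identity follows by unitarity.
\end{proof}

For $V\in\mathcal O$ put $L_V(s)=(1\otimes\pi_V)\R(s)$. Each entry of this matrix lies in $Y[[s^{-1}]]$, without completion, because the weights of $V$ are bounded above. Theorem \ref{Rmatrix} gives its block Gauss decomposition, and its $RTT$ relations in any module of $\mathcal O$. As for $Y(\mathfrak{gl}_{m|n})$, the currents can be read off from the Gauss factors.

\begin{corollary}
The coefficients of the entries of the $L_V(s)$, for irreducible $V\in\mathcal O$, generate $Y$.
\end{corollary}
\begin{proof}
The diagonal entry at the highest vector $v$ is
\[
\exp\sum_i\big(N_i[\log\lambda_i(z+s)]-\nu_i[\log b_i(z-s)]\big).
\]
Taking $\lambda=1$ and varying $\nu$ gives the $b_i(u)$. Now take $\nu=0$, $\lambda_i(u)=1+u^{-1}$ and $\lambda_j=1$ for $j\ne i$. The diagonal entry then gives all the $N_i[p]$. By \eqref{Ffirst}, the two entries joining $v$ and $x_i^-[1]v$ are, up to sign, products of this entry with $x_i^\pm[(z+s)^{-1}]$.
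\end{proof}

\section{Yangians of Cartan Matrices}
In this section $g_{ij}$ is given by \eqref{cartan}, and $\g(A)$ denotes the derived contragredient Lie superalgebra of $A$. The elements $x^\pm_{i,r}=x_i^\pm[z^r]$ and $h_{i,r}$ satisfy Drinfeld's relations \cite{D2}, as is well known in the setting of shuffle algebras. The quadratic relations are immediate from \eqref{r2} and \eqref{symbol}.

We recall why the standard Serre relations hold when $i$ is even and $m=-2a_{ij}/a_{ii}$ is a non-negative integer. By (S2), (S3) and \eqref{derivative} they reduce to $(\ad x_i^+[1])^{m+1}h_j(u)=0$. For $m=1$ this is a direct consequence of the quadratic relation for $x_i^+$. The general case follows by the Leibniz rule, since $g_{ji}$ is a product of $m$ shifts of the function for $m=1$. In particular, if these relations hold for all $j\neq i$, then $\ad x_i^+[1]$ is locally nilpotent on $Y^+$.

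\begin{proposition}\label{finite}
Let $A$ be the symmetrized Cartan matrix of a simple Lie algebra, or of the distinguished diagram of $\mathfrak{sl}_{m|n}$, $\mathfrak{osp}_{m|2n}$ with $m\ne1,3$, $D(2,1;\alpha)$, $F(4)$ or $G(3)$. Then $\g'=\g(A)$.
\end{proposition}
\begin{proof}
We use the Serre presentation of $\g(A)$ in \cite{Zh}. For these diagrams it consists of the standard Serre relations, the vanishing of the square of the odd generator, and at most two quartic relations. The weights of the quartic relations are distinct, are supported on three nodes, and are not roots.

By Theorem \ref{form}, it suffices to show that for each non-simple $\beta>0$ the space $\g_{-\beta}$ equals the span $\m$ of the commutators of negative root vectors of smaller height. By induction, $\g$ agrees with $\g(A)$ in smaller heights. The presentation then shows that $\dim\m\le1$, and that $\m=0$ unless $\beta$ is a root of $\g(A)$ or the weight of a quartic relation.

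Suppose that $0\ne x\in\m^\perp$. By Lemma \ref{key}, $x$ supercommutes with every $x_i^-[1]$. So $\langle\beta,\alpha_i^\vee\rangle\le0$ for each even node $i$, by local nilpotence. There are three cases.

\emph{The support of $\beta$ is one node.} This node must be odd. Then $g_{ii}=1$, so the symbol of $x$ is a polynomial, contradicting $d_2(x)<0$.

\emph{The support has two nodes.} If $\m=0$, then Lemma \ref{key} gives $x=0$. Otherwise $\beta$ is a non-simple root of $A_2$, $B_2$, $G_2$ or $\mathfrak{sl}_{2|1}$. Such a root is positive on some even simple coroot, which is a contradiction.

\emph{The support has at least three nodes.} Let $\m$ be spanned by $[y,y']$, possibly zero. Choose $\xi$ killed by the weights of $y$ and $y'$, but not by every simple root in the support. Then $[T(\xi),y]$ and $[T(\xi),y']$ lie in $U$, and Lemma \ref{key} gives $x=0$.
\end{proof}

For $\mathfrak{sl}_{m|n}$, Gow's quartic relation follows from its case of degree zero by applying $\ad N_{m\pm1}[p]$. So by the presentation in \cite{Gow} there is a homomorphism $Y(\mathfrak{sl}_{m|n})\to Y'$. It is an isomorphism, since both graded algebras are $U(\mathfrak{sl}_{m|n}[t])$.

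Now let $A$ be the symmetrized Cartan matrix of a Kac-Moody algebra, and let $\omega^A=\sum_{\beta>0}\Omega^A_\beta$ be formed from the root spaces of $\g(A)$. Put $\tilde h_i=h_{i,1}-\frac12h_{i,0}^2$. The formula of \cite{GNW} is
\begin{equation}\label{GNW}
\tilde h_i\mapsto\Box\tilde h_i+[h_{i,0}\otimes1,\omega^A].
\end{equation}

\begin{theorem}\label{failure}
Suppose that $A$ is invertible and that its Dynkin diagram has a full subdiagram of type $A_{n-1}^{(1)}$ with $n\ge3$. Then the right sides of \eqref{GNW} do not all commute. Hence \eqref{GNW} does not extend to a coproduct, either on $Y'$ or on the algebra defined by Drinfeld's relations alone.
\end{theorem}
\begin{proof}
The latter algebra maps onto $Y'$, so it is enough to work in $Y'$. Let $\beta$ be the sum of the $n$ simple roots of the cycle. It has multiplicity $n-1$ in $\g(A)$. Write $a_{ij}=-2d$ along the cycle, number its nodes by $a\in\mathbb Z/n\mathbb Z$, and put $u_a=z_{a+1}-z_a$.

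By \eqref{symbol}, the symbols of weight $\beta$ have a common denominator with one linear factor for each edge. Their numerators form the ideal generated by the products $\prod_a(u_a\pm d)$ in which the signs are not all equal; these correspond to the acyclic orientations of the cycle. At a common zero of these products, all the $u_a$ would equal $d$ or all would equal $-d$. This is impossible because $\sum_au_a=0$. So every polynomial occurs as a numerator.

Any division of the cycle into two or more blocks cuts at least two edges. Hence the numerators $1,u_1,\ldots,u_{n-1}$ give elements of $\g_\beta$, and $\dim\g_\beta\ge n$. Thus $\Omega_\beta\ne\Omega^A_\beta$. On the other hand, $\Omega_\gamma=\Omega^A_\gamma$ for $0<\gamma<\beta$. This follows from Proposition \ref{finite} when the support of $\gamma$ is connected, and otherwise both sides vanish.

By \eqref{r2}, $\tilde h_i$ differs from $\sum_ja_{ij}N_j[z]$ by a central element. Suppose that the right sides of \eqref{GNW} commute. Since $A$ is invertible, the elements $\Box T(\xi)+[\xi\otimes1,\omega^A]$ then commute for all $\xi\in\ft$. So do the $\widehat T(\xi)$, by Theorem \ref{Hopf}. Choose $\xi,\eta$ with $\beta(\xi)=0$ and $\beta(\eta)=1$, and with $\alpha_i(\xi)\neq0$ for some node $i$ of the cycle. Subtracting the components of weight $(-\beta,\beta)$ of the two commutators gives
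\[
[\Box T(\xi),\,\Omega_\beta-\Omega_\beta^A]=0 .
\]
By (S3), $\ad\Box T(\xi)$ multiplies the symbols of $Y^-_{-\beta}\otimes Y^+_\beta$ by a nonzero linear form. So it is injective there, and we have a contradiction.
\end{proof}

The smallest simply-laced example is the hyperbolic diagram obtained by joining one new node to a vertex of a triangle. The argument also explains why the extra root does no harm for the cycle itself. There $\beta(h_{i,0})=0$ for all $i$, so $\Omega_\beta$ does not appear in $\Delta(\tilde h_i)$.

\end{document}
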